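# A LOWER BOUND ON THE TIME TO EQUIPARTITION IN THE THERMODYNAMIC LIMIT

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We prove a lower bound on the time to equipartition in the Fermi-Pasta-Ulam β chain, in the limit $N\to\infty$ at fixed small energy density $\varepsilon$. The energy is placed, with random phases, in a smooth packet of low modes whose position and width are proportional to $N$. The packet must satisfy an explicit nonresonance condition, which limits it to somewhat less than an octave. With $g=\beta\varepsilon$, we show that the mode energies stay frozen, with probability tending to one, up to a time $g^{-2}/\ln^C(1/g)$. Up to the logarithm this is the kinetic time. Previous rigorous estimates reached at most $g^{-4/3}$.

## I. INTRODUCTION

De Luca, Lichtenberg and Ruffo [1] followed the relaxation of the FPU-β chain from a packet containing a fixed fraction of the modes. Their simulations and a heuristic diffusion argument gave an equipartition time independent of $N$ and of order $g^{-\alpha}$, with $\alpha\simeq3$. An earlier simulation [2] had suggested $\alpha\simeq1$, and [1] left this disagreement open. Later numerical work on FPU chains proposed stretched exponentials [3] and other powers [4]. Kinetic theory and recent simulations favor $\alpha=2$ [5].

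Proofs have covered much shorter times. For data drawn from the Gibbs measure, packet energies are adiabatic invariants, uniformly in $N$, for times almost $\varepsilon^{-1}$ [6, 7]. Those results do not apply to an excited packet. Bambusi and Ponno [8] prove persistence of an excited packet in the α chain, but at small total energy, so not in the thermodynamic limit.

The closest work is by Vassilev and Wu [9]. For the periodic β chain with smooth random-phase spectra and $g=N^{-\gamma}$, $0<\gamma<1$, they justify the kinetic equation to first order for times slightly below $\min(N,g^{-4/3})$. As they explain, the diagram counting of [10], on which they rely, meets an obstruction at the exponent $4/3$.

In this paper we reach the exponent 2 for a class of extensive packets, with $N\to\infty$ at fixed $g$. Instead of bounding single diagrams, we bound the Liouville operator on Wick polynomials, which retains the cancellations among diagrams.

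Several of the tools are borrowed. Wick ordering was used for kinetic problems in [11]. Estimating an interaction between square roots of the free resolvent goes back to Kato [12], and related estimates, degree by degree, are used for stochastic dynamics in [13]. Dividing by a small denominator whose zeros are matched by the numerator is the device of [6]. Frequency renormalization, and linearization about a long truncated expansion, are standard in wave turbulence [9, 10].

The Hamiltonian is
$$H=\sum_{i=0}^N\Big[\frac{p_i^2}2+\frac12(q_{i+1}-q_i)^2+\frac\beta4(q_{i+1}-q_i)^4\Big],\tag{1}$$
with $\beta>0$ and $q_0=q_{N+1}=0$. Put $\theta_j=\pi j/(2N+2)$ and $\omega_j=2\sin\theta_j$. The normal modes and their energies are defined by
$$(q_i,p_i)=\sqrt{\frac2{N+1}}\sum_{j=1}^N(Q_j,P_j)\sin 2i\theta_j,\qquad E_j=\tfrac12(P_j^2+\omega_j^2Q_j^2).\tag{2}$$

## II. INITIAL CONDITIONS AND RESULTS

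As in [1], we measure the sharing of energy by $n_{eff}=\exp(-\sum_j e_j\ln e_j)$, where $e_j=E_j/\sum_lE_l$. The initial conditions are
$$\omega_jQ_j+iP_j=\sqrt{2\varepsilon f(\theta_j)}\;e^{i\varphi_j},\tag{3}$$
with independent uniform phases $\varphi_j$. The profile $f\ge0$ is a $C^2$ function of mean one on $[0,\pi/2]$. It vanishes outside a band $[\theta_-,\theta_+]$ satisfying
$$0<\theta_-<\theta_+\le\pi/6,\qquad \sin(2\theta_--\theta_+)>2\sin^3\theta_+ .\tag{4}$$
Every ratio $\theta_+/\theta_-<2$ is allowed at sufficiently low frequency. One admissible band is $5N/64\le j\le9N/64$, which has the width $N/16$ used in [1].

Write $g=\beta\varepsilon$ and $\ell=\ln(1/g)$.

**Theorem.** *There are constants $K$ and $g_0>0$, depending only on $f$, with the following property. Fix $0<g<g_0$ and*
$$1\le T\le T_*:=g^{-2}\ell^{-4K}.$$
*With probability tending to one as $N\to\infty$, for all $0\le t\le T$,*
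$$\frac1{N\varepsilon}\sum_j|E_j(t)-E_j(0)|\le g\sqrt T\,\ell^K,\tag{5}$$
$$\frac1{N\varepsilon}\Big|\sum_j\psi(\theta_j)\big(E_j(t)-E_j(0)\big)\Big|\le g\,\ell^{3K}\quad\text{whenever }|\psi|,|\psi'|\le1,\tag{6}$$
$$n_{eff}(t)\le(1+1/\ell)\,n_{eff}(0).\tag{7}$$

Estimate (5) concerns the individual modes of a single realization, and its right side is at most $\ell^{-K}$. Estimate (6) shows that the coarse-grained spectrum is frozen much more accurately.

By (4), the band holds less than a sixth of the modes. Hence (7) shows that the level $n_{eff}/N=0.4$, used to time the relaxation in [1], is not reached before $T_*$. For these packets every law $g^{-\alpha}$ with $\alpha<2$ is false as $g\to0$.

Below, $C$ denotes constants depending only on $f$, and $g$ is small.

## III. A SCALING ESTIMATE TO ALL ORDERS

Extend $q_i$ to an odd sequence of period $2N+2$, and set
$$u_{2i}=p_i/\sqrt\varepsilon,\qquad u_{2i+1}=(q_{i+1}-q_i)/\sqrt\varepsilon .$$
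Let $(Du)_y=u_{y+1}-u_{y-1}$ and $\chi_y=(1-(-1)^y)/2$. The equations of motion become $\dot u=D(u+g\chi u^3)$ on a ring of $\Lambda=4N+4$ sites. We absorb the mean frequency shift by using $(1+3g/2)t$ as the time. This gives
$$\dot u=Du+\lambda D\big(\chi u^3-\tfrac32u\big),\qquad \lambda=\frac g{1+3g/2}.\tag{8}$$

In this section we study (8) on a shorter ring of $L$ sites, where $L$ is a multiple of 16 and $\ell^2\le L\le g^{-2}$. We show that, for times up to $L$, each order of perturbation theory costs $\lambda\sqrt L$ times a power of $\ell$.

Extend $f$ to an even function of period $\pi$. For arbitrary wave numbers $\theta_1,\dots,\theta_a$, taken modulo $2\pi$, define
$$\Omega=2\sum_{j=1}^a\sin\theta_j,\qquad v_a=\sum_{j=1}^a\sin\theta_j\prod_{l\ne j}f(\theta_l).$$

### Resonances

The first lemma is the only place in the proof where (4) is used.

**Lemma 1.** *If $a=2$ or $4$ and $\sum\theta_j\in\pi\mathbb Z$, then $|v_a|\le C|\Omega|$.*

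*Proof.* For $a=2$ we have $v_2=f(\theta_1)\Omega/2$. For $a=4$ we use the identity
$$\sum_{j=1}^4\sin\phi_j=4\sin\frac{\phi_1+\phi_2}2\,\sin\frac{\phi_1+\phi_3}2\,\sin\frac{\phi_2+\phi_3}2\qquad\Big(\sum\phi_j\in2\pi\mathbb Z\Big).\tag{9}$$

Suppose first that $\sum\theta_j\equiv0$. By (9), $\Omega$ vanishes simply on the three planes $\theta_i+\theta_j\equiv0$, $i<j\le3$. Since $f$ is even, $v_4$ vanishes there too. All three planes meet only at $\theta_1=\theta_2=\theta_3\in\{0,\pi\}$, and $v_4=0$ near these points. Elsewhere at most two meet, transversally. A $C^2$ function vanishing on $x=0$ and on $y=0$ is $O(|xy|)$, so the bound follows by compactness.

Suppose next that $\sum\theta_j\equiv\pi$ and $v_4\ne0$. Three wave numbers, say the first three, lie in the support of $f$. Write $\theta_j=\phi_j+\pi\nu_j$ with integers $\nu_j$, where $\theta_-\le|\phi_j|\le\theta_+$ for $j\le3$ and $\sum\phi_j=0$. All four $|\phi_j|$ lie in $[2\theta_--\theta_+,\pi/2]$. Since $\sum\nu_j$ is odd, one sign $(-1)^{\nu_j}$ differs from the other three. For that $j$, (9) and (4) give
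$$\tfrac12|\Omega|=\Big|\sum_l\sin\phi_l-2\sin\phi_j\Big|\ge2\sin(2\theta_--\theta_+)-4\sin^3\theta_+>0.\qquad\square$$

Put $\eta=1/L$ and $w=\eta+|\tau+\Omega|$, with $\tau$ real. We write $\int$ for the average over wave numbers in $2\pi\mathbb Z/L$, and $\int_\Theta$ for the average conditioned on $\sum\theta_j\equiv\Theta$.

**Lemma 2.** *Let $s=4|\sin(\Theta/2)|$. Uniformly in $\tau$ and $\Theta$,*
$$\int_\Theta\frac1w\le\frac{C\ell}{\sqrt{(\eta+|\tau-s|)(\eta+|\tau+s|)}}\qquad(a=2),\tag{10}$$
$$\int_\Theta\frac{|\sin\Theta|+|\sin\theta_3|}w\le C\ell^2\qquad(a=3),\tag{11}$$
$$\int_\Theta\frac1w\le C\ell^3\qquad(a\ge4).\tag{12}$$

*Proof.* Across a grid cell, $w$ changes by a bounded factor and the numerators by $O(\eta)$. We may therefore use integrals in (10) and (11).

For $a=2$ we have $\Omega=s\cos q$ with $q$ uniform. The case $|\tau|>8$ is immediate. Otherwise (10) follows from
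$$\frac1{\eta+|x|}\le C\int_\eta^{24}\frac{d\mu}{\mu^2+x^2}\quad(|x|\le12),$$
$$\frac1{2\pi}\int_0^{2\pi}\frac{\mu\,dq}{\mu^2+(\tau+s\cos q)^2}\le\big|(\tau+i\mu)^2-s^2\big|^{-1/2}.$$

For $a=3$, put $\theta_3=\Theta-2\phi$, call the numerator $\varpi$, and define
$$h(\phi)=\tau+2\sin(\Theta-2\phi)+4\sin\phi,\qquad h'=8\sin\frac{\Theta-\phi}2\,\sin\frac{\Theta-3\phi}2 .$$
Apply (10) to $\theta_1,\theta_2$. The factors under the root are $\eta+|h(\phi)|$ and $\eta+|h(\phi+\pi)|$, and the larger is at least $\eta+|\sin\phi|$. The left side of (11) is thus at most $C\ell$ times
$$\int\frac{\varpi\,d\phi}{\sqrt{(\eta+|\sin\phi|)(\eta+|h|)}}
\le\Big[\int\frac{\eta+|h'|}{\eta+|h|}d\phi\Big]^{1/2}\Big[\int\frac{\varpi^2\,d\phi}{(\eta+|\sin\phi|)(\eta+|h'|)}\Big]^{1/2}.$$
The first bracket is $O(\ell)$, because $h$ has boundedly many intervals of monotonicity.

For the second bracket, consider $|\sin\phi|$, $|\sin\frac{\Theta-\phi}2|$ and $|\sin\frac{\Theta-3\phi}2|$. If two of them are at most $\delta$, then $\phi$ and $\Theta$ are within $C\delta$ of $\pi\mathbb Z$, so $\varpi\le C\delta$. Hence the two largest are at least $\varpi/C$. The integrand is therefore at most $C/(\eta+s_{\min})$, where $s_{\min}$ is the smallest of the three. Its integral is $O(\ell)$, which proves (11).

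By (11), the three-wave average of $1/w$ is at most $C\ell^2/(\eta+|\sin\Theta|)$. Averaging over the remaining wave numbers gives (12). $\square$

### The Liouville operator on Wick polynomials

Set $M=\lceil100\ell\rceil$. We need only polynomials in $u$ of degree at most $2M+2$. With $\hat u(\theta)=\sum_ye^{i\theta y}u_y$, write
$$F=\sum_m\int\hat F_m(\theta_1,\dots,\theta_m)\prod_j\hat u(\theta_j),\qquad\|F\|^2=\sum_m\int|\hat F_m|^2,$$
with $\hat F_m$ symmetric. By Parseval's identity, $\|F\|$ is also the Euclidean norm of the symmetric coefficient tensors in the variables $u_y$.

Let $S$ be the circulant matrix with eigenvalues $f(\theta)/\sigma$, where $\sigma=\int f$ is the grid average. Thus $S_{yy}=1$. Wick ordering is the map
$$:\!F\!:\;=e^{-\Delta_S/2}F,\qquad \Delta_S=\sum_{y,z} S_{yz}\partial_y\partial_z .$$

Expanding the solution of (8) formally in $\lambda$ defines polynomials $F_n(t)$ by
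$$:\!F\!:(u(t))=\sum_n\lambda^n:\!F_n(t)\!:(u(0)).$$

**Proposition 1.** *Let $\deg F\le2$, $n\le M$ and $0\le t\le L$. Then $\deg F_n\le2n+2$ and*
$$\|F_n(t)\|+\|\dot F_n(t)\|\le\ell^{C(n+1)}L^{n/2}\|F\|.\tag{13}$$

*Proof.* Conjugating the Liouville operator of (8) by Wick ordering replaces $u_y$ by $u_y+(S\partial)_y$. The harmonic part $\mathcal L_0$ is unchanged, since $DS$ is antisymmetric. It multiplies $\hat F_m$ by $-i\Omega$. Because
$$\chi u^3-\tfrac32u=\chi(u^3-3u)-\tfrac32(-1)^yu,$$
the coefficient of $\lambda$ becomes
$$\mathcal L_1=-\sum_y\Big[\chi_y\sum_{b=0}^3\binom3bu_y^b(S\partial)_y^{3-b}-\tfrac32(-1)^y\big(u_y+(S\partial)_y\big)\Big](D\partial)_y .\tag{14}$$
Thus $\dot F_n=\mathcal L_0F_n+\mathcal L_1F_{n-1}$, which gives the bound on the degree.

*Step 1: vertices.* A vertex of type $(a,b)$, parity $\nu\in\{0,1\}$ and kernel $k$ replaces $a$ arguments $\theta$ by $b$ arguments $\theta'$:
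$$\hat F_m\mapsto\frac{m!}{(m-a)!}\,\mathrm{Sym}\int_{\sum\theta'+\nu\pi}k(\theta';\theta)\,\hat F_m(\theta,\zeta).$$
Here the average is over $\theta$, and $\zeta$ denotes the other arguments.

The operator (14) is a sum of vertices of types $(a,4-a)$, with either parity, and $(a,2-a)$, with $\nu=1$. In each case $a\ge1$ and the kernel is a bounded constant times $v_a$.

Define $\|B\|_*=\sup_\tau\|w^{-1/2}Bw^{-1/2}\|$, where $w$ acts on each $\hat F_m$ by multiplication. Symmetrization is an orthogonal projection commuting with $w$, and $\zeta$ only shifts $\tau$. For $b\ge1$, the Cauchy-Schwarz inequality at fixed $\zeta$ and $\Theta=\sum\theta$ gives
$$\|B\|_*^2\le\ell^C\sup_{\tau,\Theta}\int_\Theta\int_{\Theta+\nu\pi}\frac{|k|^2}{w(\theta)\,w(\theta')}.\tag{15}$$
For $b=0$ only $\Theta=\nu\pi$ occurs. Since $\int_{\nu\pi}|\hat F_m|^2\le L\int|\hat F_m|^2$, we get instead
$$\|B\|_*^2\le\ell^CL\,\sup_\tau\frac1{\eta+|\tau|}\int_{\nu\pi}\frac{|k|^2}{w(\theta)}.\tag{16}$$
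Without the weights, the same argument gives $\|B\|\le\ell^C\sqrt L$ for every vertex with bounded kernel.

*Step 2: vertices with $b\ge1$.* Write $\mathcal L_1=A+V$, where $V$ collects the vertices with $b=0$. We claim that
$$\|A\|_*\le\ell^C\sqrt L .\tag{17}$$

For types $(1,3)$ and $(3,1)$, bound $1/w$ by $L$ on the side with one argument, and use (11) on the other. This applies because $v_1^2\le|\sin\Theta|$ and $v_3^2\le C\sum_j|\sin\theta_j|$.

For type $(1,1)$ the two weights are $\eta+|\tau\pm2\sin\theta|$. Their product is at least $\eta|\sin\theta|$, which suffices.

For type $(2,2)$ we have $|v_2|\le Cs$, since $f$ is even and Lipschitz. If $\nu=0$, (10) bounds the integral in (15) by $Cs^2\ell^2/[\eta(\eta+s)]\le CL\ell^2$. If $\nu=1$, (10) produces the inverse square roots of the four factors
$$\eta+|\tau\pm s|,\qquad\eta+|\tau\pm s'|,\qquad\text{where } s^2+s'^2=16.$$
At least two of these factors exceed one, as is seen by treating $|\tau|\le1$ and $|\tau|>1$ separately. The integral is again at most $CL\ell^2$. This proves (17).

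*Step 3: removal of $V$.* Estimate (16) is too weak for $V$, so we eliminate it. Let $\Gamma$ be obtained from $V$ by dividing each kernel by $i\Omega$, with the value zero where $\Omega=0$. By Lemma 1 its kernels are bounded and $[\Gamma,\mathcal L_0]=-V$. In particular $\|\Gamma\|\le\ell^C\sqrt L$.

Both $\Gamma$ and $V$ are differential operators with constant coefficients, so they commute. The coefficients of $A$ have degree at most three. Therefore
$$e^{\lambda\Gamma}(\mathcal L_0+\lambda\mathcal L_1)e^{-\lambda\Gamma}=\mathcal L_0+\sum_{j=1}^4\lambda^jB_j,\qquad B_j=\frac{\mathrm{ad}_\Gamma^{\,j-1}A}{(j-1)!}.\tag{18}$$

By the Leibniz rule, the commutator of $\Gamma$ with a vertex is a sum of boundedly many vertices. In each, $\Gamma$ absorbs at least one of the arguments $\theta'$. One of the two selection rules fixes an absorbed wave number, and the other becomes the rule of the new vertex. The new kernel is thus a bounded multiple of an average of products of the old kernels, so it is bounded.

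The kernels of $A$ are odd under reversal of all wave numbers, and those of $\Gamma$ are even. Hence all kernels in (18) are odd. Also, $a\ge1$ and $a+b$ is even for all these vertices. We claim that
$$\|B_j\|_*\le\ell^CL^{j/2}.\tag{19}$$

For $j=1$ this is (17). The trivial bound $1/w\le L$ in (15) and (16) gives $\ell^CL$ when $b\ge1$ and $\ell^CL^{3/2}$ when $b=0$. Only the vertices of $B_2$ with $b=0$ remain, and there are three cases.

- If $a\ge4$, (12) and (16) give $\ell^CL$.
- If $a=2$ and $\nu=1$, the supremum in (16) is at most $CL\ell$. This follows from (10) with $s=4$ when $|\tau|\le1$, and from $1/w\le L$ otherwise.
- If $a=2$ and $\nu=0$, the vertex vanishes. Its kernel $k(\theta,-\theta)$ is odd in $\theta$, while $\hat F_m(\theta,-\theta,\zeta)$ is even.

*Step 4: time evolution.* Let $z=\eta+i\tau$ and $G=(z-\mathcal L_0)^{-1}$. For $n\ge1$, the coefficient of $\lambda^n$ in the evolution generated by (18) is a sum of at most $2^n$ terms
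$$\frac1{2\pi}\int_{\mathbb R} e^{zt}\,GB_{j_1}G\cdots B_{j_r}G\,d\tau,\qquad j_1+\dots+j_r=n .$$
Here $|e^{zt}|\le e$ and $\|w^{1/2}Gw^{1/2}\|\le\sqrt2$. By (19), the matrix element of the integrand between polynomials $F'$ and $F$ is at most
$$\ell^{Cn}L^{n/2}\,\|w^{-1/2}F'\|\,\|w^{-1/2}F\|.$$

On $|\tau|\le10M$, the integral of $\|w^{-1/2}F\|^2$ is at most $C\ell\|F\|^2$, and we apply Cauchy-Schwarz. On $|\tau|>10M$ we use $\|G\|\le2/|\tau|$ and $\|B_j\|\le\ell^C\sqrt L$. Each term therefore has norm at most $\ell^{Cn}L^{n/2}$.

The Taylor coefficients of $e^{\pm\lambda\Gamma}$ obey the same bound, so undoing (18) proves (13) for $F_n$. The equation for $\dot F_n$ gives the rest. $\square$

## IV. PASSAGE TO THE THERMODYNAMIC LIMIT

### The exact motion on a short ring

Let $\xi=(\xi_y)_{-L/2<y\le L/2}$ be a centered Gaussian vector with covariance
$$S'_{yz}=c(y-z),\qquad c(d)=\frac1{2\pi}\int_0^{2\pi}f(\theta)e^{id\theta}d\theta .$$
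This will be the limiting law of a window of the long chain. Close the window into a ring, let $u$ solve (8) with $u(0)=\xi$, and put $u^0=e^{tD}\xi$. Also define
$$Y_d(u)=\sum_{0\le y<L/8}u_yu_{y+d},\qquad0\le d\le L/8 .$$

**Proposition 2.** *There is a constant $C_0\ge1$ such that, if $\rho:=g\sqrt L\,\ell^{C_0}\le1/3$, then with probability at least $1-g^{50}$,*
$$|u^0_y|<\ell^{C_0},\qquad|u_y-u^0_y|<2\rho,\qquad|Y_d(u)-Y_d(u^0)|<2\rho\sqrt L\tag{20}$$
*for all $y$, all $d$ and all $0\le t\le L$.*

*Proof.* We have $|c(d)|\le C/(1+d^2)$ and $\sigma S_{yz}=\sum_jc(y-z+jL)$. Hence $\sigma=1+O(L^{-2})$ and
$$|\sigma S_{yz}-S'_{yz}|\le C(L-|y-z|)^{-2}.$$
So $S'-S$ has bounded Hilbert-Schmidt norm, and $\|\Delta_{S'-S}\|\le Cm^2$ on polynomials of degree $m$. Moreover, $:\!F\!:$ is the Wick ordering of $e^{\Delta_{S'-S}/2}F$ with respect to $S'$.

We use two standard facts [14]. The Wick ordering with respect to $S'$ of a homogeneous $F$ of degree $m$ has second moment at most $m!\,\|S'\|^m\|F\|^2$. A polynomial $X$ of degree $m$ in Gaussian variables satisfies $\|X\|_p\le(p-1)^{m/2}\|X\|_2$ for $p\ge2$. Since $\|S'\|\le\max f$, taking $p=\ell$ gives
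$$\|:\!F\!:(\xi)\|_\ell\le\ell^{C(m+1)}\|F\|\qquad(\deg F\le m\le2M+2).\tag{21}$$

Let $u_y^{(n)}$ and $Y_d^{(n)}$ be the Taylor coefficients in $\lambda$ of $u_y(t)$ and $Y_d(u(t))$. Apply (13) and (21) to $F=u_y$ and to $F=Y_d$, whose norms are $1$ and at most $\sqrt L$. Derivatives in $\xi_z$ commute with Wick ordering and cost a factor $m$. The inequality
$$\sup_t|X|^\ell\le|X(0)|^\ell+\ell\int_0^L|X|^{\ell-1}|\dot X|\,dt$$
brings the supremum in time inside the norm, at the bounded cost $(1+\ell L)^{1/\ell}$.

By Markov's inequality, a variable exceeds $e^{60}$ times its $L^\ell$ norm with probability at most $g^{60}$. There are fewer than $g^{-10}$ variables to control. So, for large $C_0$ and outside an event of probability $g^{50}$, the first bound in (20) holds and
$$\lambda^n\Big(|u_y^{(n)}|+|\partial_zu_y^{(n)}|+L^{-1/2}|Y_d^{(n)}|\Big)\le\rho^n\qquad(1\le n\le M).\tag{22}$$

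It remains to compare $u$ with $\Phi=\sum_{n\le M}\lambda^nu^{(n)}$. The function $\Phi$ solves (8) up to an error $\mathcal E$ made of terms of order greater than $M$. Since $\rho^M\le g^{100}$, both $\mathcal E$ and its Jacobian $\partial_\xi\mathcal E$ have norm at most $g^{90}$. By (22), $Z=\partial_\xi\Phi$ has norm at most $2L$.

Let $U(t)$, with $U(0)=1$, be the fundamental matrix of (8) linearized at $\Phi$. It satisfies $\dot U=DWU$ with $W$ diagonal. Differentiation shows that $U^{-1}DU^{-\mathsf T}$ is constant, so $U^{-1}D=DU^{\mathsf T}$. Also, $U-1$ has its range in the range of $D$. With the pseudoinverse $D^+$, which has norm at most $L$, we obtain
$$U^{-1}=1-DU^{\mathsf T}D^+(U-1).$$
As long as $\|U\|\le8L$, this gives $\|U^{-1}\|\le CL^3$. Then the identity
$$Z(t)=U(t)\Big(1+\int_0^tU^{-1}\partial_\xi\mathcal E\,ds\Big)$$
improves the bound to $\|U\|\le4L$. By continuity it holds on all of $[0,L]$, and $\|U(t)U(s)^{-1}\|\le CL^4\le g^{-8}$.

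While $\|u-\Phi\|\le1$, Duhamel's formula now gives
$$\|u-\Phi\|(t)\le g^{-10}\Big(g^{90}+\sup_{s\le t}\|u-\Phi\|^2(s)\Big).$$
By continuity, $\|u-\Phi\|\le2g^{80}$ throughout. Also $Y_d(\Phi)=\sum_{n\le M}\lambda^nY_d^{(n)}+O(g^{90})$. Summing (22) proves (20). $\square$

The data satisfying (20) form an open set $\mathcal O\subset\mathbb R^L$.

### Finite speed of propagation

The next lemma uses an iteration familiar from the dynamics of infinite lattices [15].

**Lemma 3.** *Let $u,\tilde u$ solve (8) at the sites $|y|\le L/2-2$ for $0\le t\le t_0\le L/400$, with equal initial data on $|y|<L/2$. Suppose $gu_y^2\le1$ and $g\tilde u_y^2\le1$ at all odd sites $|y|<L/2$ during this time. Then $|u_y-\tilde u_y|\le g^{50}$ for $|y|\le L/4$ and $t\le t_0$. The same holds with $\lambda$ replaced by zero.*

*Proof.* The difference $\delta$ satisfies $\dot\delta=DW\delta$, with $W$ diagonal and $|W_y|\le4$. It is at most $2g^{-1/2}$ at odd sites, and hence at most $CLg^{-1/2}$ at even sites. The maxima $m_k=\max_{|y|\le k}|\delta_y|$ obey $m_k(t)\le8\int_0^tm_{k+1}\,ds$. Iterating $n=L/8$ times from $k=L/4$ gains the factor $(8t_0)^n/n!\le2^{-L/8}$. Since $L\ge\ell^2$, this is smaller than any power of $g$. $\square$

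### Proof of the theorem

Now let $u$ be the solution on the ring of $\Lambda$ sites with data (3), and let $u^0=e^{tD}u(0)$. Brackets $\langle\cdot\rangle$ denote averages over sites.

It suffices to reach the rescaled time $T'=2T$. Take $K=C_0+2$, and let $L$ be the least multiple of 16 above $400T'+\ell^2$. Then $\rho\le Cg\sqrt T\,\ell^{K-1}<1/3$. Note that $L$ does not depend on $N$.

*Step 1: the initial windows.* Each $u_y(0)$ is a sum of independent centered terms of size $O(N^{-1/2})$. From (2) and (3),
$$\mathbf E\,u_y(0)u_z(0)=c_\Lambda(y-z)-(-1)^yc_\Lambda(y+z),\qquad c_\Lambda(d)=\sum_jc(d+j\Lambda).$$
Consider windows of length $L$ centered at even sites $x,x'$, where the distances of $2x$, $2x'$ and $x\pm x'$ from $\Lambda\mathbb Z$ tend to infinity. By the central limit theorem they converge to two independent copies of $\xi$. This covers all but a vanishing fraction of the pairs.

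A second moment calculation then shows that the average over even $x$ of a bounded continuous function of the window converges in probability to its Gaussian mean. The same holds for polynomials, since all moments are bounded uniformly in $N$.

Let $\mathcal H_y=u_y^2/2+g\chi_yu_y^4/4$ be the energy density. With probability tending to one,

- $\langle\mathcal H(0)\rangle\le1$ and $\langle\mathcal H(0)^2\rangle\le C$;
- at most a fraction $2g^{50}$ of the windows lie outside the open set $\mathcal O$.

The rest of the argument is deterministic on this event. By conservation of energy, $\langle u^2\rangle\le2$ and $\langle(u^0)^2\rangle\le2$ at all times.

*Step 2: regular sites.* We must exclude fast disturbances arriving from distant bad windows. Put $R=g^{-20}$. Call an even site $x$ regular if all windows with even centers within distance $R$ of $x$ lie in $\mathcal O$, and
$$\int_0^{T'}\sum_{|y-x|\le2R}\big[u_y^2+(u^0_y)^2\big]dt\le g^{-10}RT'.\tag{23}$$
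By Step 1 and Markov's inequality, the fraction of even sites that are irregular is at most $Cg^{10}$.

Let $x$ be regular. At odd sites $|\dot u_y|\le|u_{y+1}|+|u_{y-1}|$, so (23) gives
$$\int_0^{T'}\max_{y\text{ odd},\,|y-x|\le R}|\dot u_y|\,dt\le2T'g^{-15}\le g^{-17}.$$
Divide $[0,T']$ into at most $g^{-17}+1$ intervals, on each of which these $u_y$ vary by at most one.

We claim the following for every even $x'$ with $|x'-x|\le R-kL$. Up to the end of the $k$th interval, $u$ agrees within $g^{50}$, on $|y-x'|\le L/4$, with the short-ring solution started from the window at $x'$.

For $k=0$, meaning $t=0$, this is trivial. If it holds for $k$, then (20) gives $|u_y|\le\ell^C$ on $|y-x|\le R-kL$ up to that time. At the odd sites there, $|u_y|\le\ell^C+1$ through the next interval. Lemma 3, applied from time zero, proves the claim for $k+1$.

Since $kL\le2g^{-19}<R$ throughout, the comparison holds at $x'=x$ up to time $T'$. The same argument applies to $u^0$. Thus (20) holds for the long chain, up to negligible errors, within distance $L/4$ of every regular site.

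*Step 3: the remaining sites.* Let $I$ consist of the irregular even sites and their right neighbors, so $|I|\le Cg^{10}\Lambda$. The energy current across a bond is a bounded multiple of the product of the values of $u+g\chi u^3$ at its ends. Every boundary bond of $I$ lies within distance two of a regular site, so its current is at most $\ell^C$. Hence
$$\sum_{y\in I}\mathcal H_y(t)\le\Big(|I|\sum_y\mathcal H_y(0)^2\Big)^{1/2}+|I|\,T'\ell^C\le g^4\Lambda .\tag{24}$$
The harmonic energy of $u^0$ obeys the same bound.

*Step 4: mode energies.* Step 2 and (24) give $\langle(u-u^0)^2\rangle\le C\rho^2$. The mode energies of $u^0$ are constant. By Parseval's identity and Cauchy-Schwarz, the left side of (5) is at most $C\rho$. This proves (5).

For (6), take $T=T_*$. From (2),
$$\langle u_yu_{y+2k}\rangle=\frac1{(N+1)\varepsilon}\sum_jE_j\cos2k\theta_j .\tag{25}$$
The sum of $Y_{2k}$ over all even translates equals $(L/16)\sum_yu_yu_{y+2k}$. We use (20) for the regular translates. By (24) and the bound $|u_y|\le\ell^C$ outside $I$, the irregular translates contribute $O(Lg^4\Lambda)$, and likewise for $u^0$. So for $k\le L/16$, (25) changes in time by at most
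$$C\rho/\sqrt L+Cg^4\le Cg\ell^{C_0}.$$
For every $k$, (25) is bounded by 2.

Now expand $\psi=\sum_{k\ge0}\psi_k\cos2k\theta$. Since $\sum k^2\psi_k^2\le C$, we have $\sum|\psi_k|\le C$ and
$$\sum_{k>L/16}|\psi_k|\le CL^{-1/2}\le Cg\ell^{2K}.$$
This proves (6).

Finally, $\ln(n_{eff}/N)=N^{-1}\sum_j\mathsf s(Ne_j)$, where $\mathsf s(x)=-x\ln x$. The numbers $Ne_j(0)$ are bounded. For bounded $x\ge0$ and any $x'\ge0$ we have $\mathsf s(x')-\mathsf s(x)\le C|x'-x|^{1/2}$. By (5) and Cauchy-Schwarz, $\ln n_{eff}$ increases by at most $C\ell^{-K/2}$. Since $K\ge3$, (7) follows. $\square$

## V. CONCLUSIONS AND DISCUSSION

For the packets (3) and (4), we have proved that the time to equipartition in the thermodynamic limit is at least $(\beta\varepsilon)^{-2}$ divided by a power of $\ln(1/\beta\varepsilon)$. To our knowledge this is the first proof that a state of the FPU chain far from equilibrium, at positive energy density, survives to within logarithms of the kinetic time. Randomness is assumed only for the initial phases.

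The theorem of [9] allows every smooth spectrum and identifies the kinetic drift. For our packets that drift vanishes, by Lemma 1, so [9] asserts freezing of the mean spectrum up to almost $g^{-4/3}$. We raise this exponent to 2, take $N\to\infty$ at fixed $g$, and control single realizations.

The result has three limitations. First, it is only a lower bound. It excludes $\alpha\simeq1$ for these packets, but it does not prove that equipartition occurs or decide between $\alpha=2$ and $\alpha=3$. If the kinetic prediction [5] is correct, our exponent is optimal.

Second, the particular packet simulated in [1], uniform on $N/64\le j\le5N/64$, is not covered. It has sharp edges and spans more than an octave. A band that wide can contain three members of a nontrivial resonant quartet, and then Lemma 1 fails.

Third, $K$ and $g_0$ have not been optimized. The theorem describes the limit of small energy density and gives no numerical bound at the energies used in [1].
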